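\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cla}[thm]{Claim}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\ }
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\sys}{sys}

\title{On the successive minima of the Jacobian\\ of a Riemann surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \textit{Jacobian} of a compact Riemann surface of genus $g$ is a \textit{principally polarized abelian variety} whose lattice has unusually short vectors. The square of its $k$-th successive minimum was bounded by a multiple of $\log g$ by Buser and Sarnak for $k=1$, by Muetzel for $k=2$, and by Balacheff, Parlier and Sabourau for $k\le\theta g$ with $\theta<1$ fixed. We determine the largest possible size of every successive minimum, up to absolute constant factors. In particular, the logarithmic bound fails whenever $k/g\to1$, and the sharp bound for $k=g$ has order $g^{1/3}$. For large $g$ we also obtain the bound $\frac{2}{\pi}\log(5g)$ for all $k\le g\exp(-\sqrt{\log g})$.
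\end{abstract}

\section{Introduction}

A \textit{principally polarized abelian variety (PPAV)} of dimension $g$ is a complex torus $\C^g/\Lambda$ with a positive definite hermitian form whose imaginary part is integral and unimodular on $\Lambda$. The form makes $\Lambda$ a Euclidean lattice of rank $2g$ and determinant $1$. A compact Riemann surface $S$ of genus $g\ge2$ gives rise to a PPAV, its \textit{Jacobian} $J(S)$. The lattice of $J(S)$ may be identified with the real harmonic $1$-forms on $S$ with integral periods, normed by
\[
\|\omega\|^2=\int_S\omega\wedge{*\omega}.
\]
The Schottky problem asks which PPAVs are Jacobians. A geometric approach to it is to compare \textit{successive minima}. Here $m_k(J(S))$ is the least $r$ such that the lattice contains $k$ linearly independent vectors of norm at most $r$. We put
\[
\eta_k(g)=\sup\{m_k(J(S))^2 \mid S \text{ has genus } g\}.
\]
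There are PPAVs for which $m_1^2$ has order $g$ (see \cite{bs}). For Jacobians, Buser and Sarnak \cite{bs} proved:

\begin{thm}\label{thm:bs}
There is a constant $c>0$ such that for all $g\ge2$
\[
c\log g\le\eta_1(g)\le\frac3\pi\log(4g-2).
\]
\end{thm}

The main theorem of Muetzel \cite{mu} extends the upper bound to the second minimum: $\eta_2(g)\le3.1\log(8g-7)$. Balacheff, Parlier and Sabourau \cite{bps} then showed that for $0<\theta<1$
\begin{equation}\label{eq:bps}
\eta_k(g)\le\frac{2^{17}}{1-\theta}\log(g+1)\qquad\text{if } k\le\theta g.
\end{equation}
They deduced this from a bound on the lengths of homologically independent loops. They proved that the range of $k$ is optimal for loops, and left the corresponding question for Jacobians open. For hyperelliptic surfaces, bounds independent of $g$ are given in \cite{mu} and \cite{bmm}.

Our main theorem gives the order of $\eta_k(g)$ for all $k$ and $g$.

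\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $g\ge2$ and $1\le k\le g$, and put $h=g-k+1$. Then
\[
c\,\Phi\le\eta_k(g)\le C\,\Phi,\qquad\text{where}\quad
\Phi=\left(\frac gh\cdot\frac{\log^2(2h)\,\log(2g)}{\log(2g/h)}\right)^{1/3}.
\]
For $g<k\le2g$ we have $\eta_k(g)=\infty$.
\end{thm}

The last assertion is a standard consequence of pinching and is included for completeness. The theorem answers the question from \cite{bps}:

\begin{cor}\label{thm:cor}
We have $c\,g^{1/3}\le\eta_g(g)\le C\,g^{1/3}$. For a sequence $k=k(g)$, the bound $\eta_k(g)=O(\log g)$ holds if and only if $\limsup k/g<1$.
\end{cor}

By contrast, on hyperbolic surfaces the sharp bound for the lengths of $g$ homologically independent loops has order $g^{1/2}$ (see the introduction of \cite{bps}).

For large genus we also lower the coefficients $3/\pi$ of \cite{bs} and $3.1$ of \cite{mu}, for many minima at once.

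\begin{thm}\label{thm:small}
There is a $g_0$ such that every compact Riemann surface $S$ of genus $g\ge g_0$ satisfies
\[
m_k(J(S))^2\le\frac2\pi\log(5g)\qquad\text{for all } k\le g\exp(-\sqrt{\log g}).
\]
\end{thm}

We have not computed $c$, $C$ or $g_0$, so the explicit bounds of \cite{bs} and \cite{mu} are not superseded in small genus. We do not claim that $2/\pi$ is optimal.

We take from \cite{bs} the use of collars, and from \cite{bps} the idea of finding independent classes as short cycles of a graph on the surface. To go beyond (\ref{eq:bps}) we repeatedly remove long cylinders and record them by a measure. Our examples are variants of Buser's hairy torus \cite{b} with its hairs glued in pairs, which is used for loops in \cite{bps}. Here the hairs are joined along an expander graph and have a carefully chosen length.

\section{Relating lattice vectors of the Jacobian to maps into the circle}

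From now on $c$ and $C$ denote positive absolute constants that may change from line to line. A \textit{surface} $X$ is a closed Riemann surface, possibly disconnected. Its genus is the sum of the genera of its components. Homology has real coefficients unless stated otherwise.

For a Lipschitz map $u:X\to\R/\Z$, let $E(u)=\int_X|du|^2$ be its energy and let $[u]\in H_1(X,\Z)$ be the Poincar\'e dual of the class of $du$. If $u$ is smooth, $[u]$ is the class of any regular level set. Harmonic forms minimize the energy in their class. Hence the lattice of the Jacobian is $H_1(X,\Z)$ with the norm
\[
\|\xi\|^2=\min\{E(u)\mid [u]=\xi\}.
\]

A \textit{cylinder of height $a$} is a conformally embedded copy of $\R/\Z\times[0,a]$. Its \textit{core} is its middle circle. The map $(x,y)\mapsto y/a$, extended by $0$, represents the class of the core and has energy $1/a$. For a simple closed hyperbolic geodesic $\alpha$ with an embedded collar of width $w$, this is the capacity bound of \cite{bs}:
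\begin{equation}\label{eq:cap}
\|[\alpha]\|^2\le\frac{\ell(\alpha)}{\pi-2\arcsin(1/\cosh w)}.
\end{equation}

For a finite Borel measure $\mu$ on $X$, of total mass $|\mu|$, and a subspace $V\subset H_1(X)$, we define
\[
N(X,\mu,V)=\inf\{E(u)+\mu(\{u\ne0\})\mid [u]\notin V\}.
\]
Taking for $V$ the span of the lattice vectors of norm less than $m_k$, we see that
\begin{equation}\label{eq:mk}
m_k(J(S))^2\le\sup\{N(S,0,V)\mid\dim V\le k-1\}.
\end{equation}

\begin{lem}\label{lem:squeeze}
Let $[u]\notin V$, $E(u)\le E$ and $\mu(\{u\ne0\})\le\nu$. Then $N(X,\mu,V)\le E+2\sqrt{E\nu}$.
\end{lem}

\head{proof of Lemma~\ref{lem:squeeze}}
Divide $\R/\Z$ into $n$ equal arcs, starting at $0$. Let $\psi_j$ be the map of degree one that wraps the $j$-th arc linearly around $\R/\Z$ and sends the rest to $0$. Then $[\psi_j\circ u]=[u]$ and $\sum_jE(\psi_j\circ u)\le n^2E$. The sets $\{\psi_j\circ u\ne0\}$ are disjoint subsets of $\{u\ne0\}$. Averaging over $j$ gives $N\le nE+\nu/n$. Take $n=\lfloor\sqrt{\nu/E}\rfloor+1$. $\square$

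\medskip
We now describe the surgery. Let $A_1,\dots,A_n\subset X$ be disjoint cylinders of heights $a_i$ whose cores span a subspace $I\subset V$. Cut $X$ along the cores. Each half of $A_i$ is conformally $\{e^{-\pi a_i}\le|z|\le1\}$, with the core as inner boundary. Complete it to the unit disk $D$ and put $a_D=a_i$. We say that the resulting surface $X'$ is obtained by \textit{cutting the cylinders}.

The image in $H_1(X)$ of the homology of the complement of the cores is $I^\perp$, the orthogonal of $I$ for the intersection form. This identifies $H_1(X')$ with $I^\perp/I$. Put $V'=(V\cap I^\perp)/I$.

\begin{lem}\label{lem:cut}
Assume that $a_i\ge a\ge4$ for all $i$. Let $Y$ be a union of components of $X'$ such that the homology of every other component lies in $V'$, and let $V_Y=V'\cap H_1(Y)$. Then
\[
\genus(Y)-\dim V_Y\ge\genus(X)-\dim V.
\]
Moreover, there is a measure $\mu_Y$ on $Y$ with $|\mu_Y|\le|\mu|+\sum_{D\subset Y}1/a_D$ and
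\[
N(X,\mu,V)\le(1+6e^{-\pi a/4})\,N(Y,\mu_Y,V_Y).
\]
\end{lem}

\head{proof of Lemma~\ref{lem:cut}}
Passing to $X'$ lowers the genus by $\dim I$, and the dimension of the subspace by at least $\dim I$. Discarding a component of genus $p$ lowers them by $p$ and $2p$. This proves the first inequality.

For the second we collapse each cap to a random point, in the manner of the deformation theorem of Federer and Fleming \cite{ff}. Consider one disk $D$ and put $r=e^{-\pi a_D/4}<1/20$, so that the half-cylinder is $\{r^4\le|z|\le1\}$. Define
\[
\kappa(z)=\begin{cases}0,&|z|\le r^2,\\ 2(|z|-r^2)\,z/|z|,&r^2\le|z|\le2r^2,\\ z,&|z|\ge2r^2,\end{cases}
\qquad
\tau_\zeta(z)=z+\zeta\min\{1,2-2|z|\},
\]
where $\zeta$ is uniformly distributed in $\{|\zeta|<r\}$. The map $\tau_\zeta$ is a homeomorphism of $D$ that fixes the boundary and is a translation on $\{|z|\le1/2\}$. Its dilatation is at most $(1+2r)/(1-2r)\le1+5r$. So $\tau_\zeta\circ\kappa$ maps $\{|z|>r^2\}$ homeomorphically onto $D\setminus\{\zeta\}$, and its dilatation at the preimage of $w$ is at most
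\begin{equation}\label{eq:dil}
1+5r+\frac{2r^2}{|w-\zeta|}\,\mathbf 1_{\{|w-\zeta|\le2r^2\}}.
\end{equation}
For each $w$, the mean of (\ref{eq:dil}) over $\zeta$ is at most $1+5r+8r^2\le1+6r$.

Doing this in every disk, and using the identity elsewhere, we obtain a random map $\Pi$ from the complement of the cores to $X'$. Let $\mu_Y$ be the restriction to $Y$ of the mean of the measure $\Pi_*\mu+\sum_D\delta_{\zeta_D}/a_D$. Its mass is bounded as required.

Let $u:Y\to\R/\Z$ satisfy $[u]\notin V_Y$, and extend $u$ to $X'$ by $0$. Define $v=u\circ\Pi$ outside the rings $\{r^4\le|z|\le r^2\}$. Such a ring has height $a_D/4$. On it, let $v$ vary linearly in $\log|z|$ from $0$ on the core to a representative of $u(\zeta_D)$ in $[-\frac12,\frac12]$. This costs energy at most $1/a_D$, and nothing if $u(\zeta_D)=0$. Also $\{v\ne0\}\subset\Pi^{-1}(\{u\ne0\})$. By (\ref{eq:dil}), the mean of $E(v)+\mu(\{v\ne0\})$ is therefore at most
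\[
(1+6e^{-\pi a/4})E(u)+\mu_Y(\{u\ne0\}).
\]
Finally, $v$ is a Lipschitz map on $X$ that vanishes on the cores and equals $u$ outside the cylinders. So $[v]$ lies in $I^\perp$ and projects to $[u]$. Hence $[v]\notin V$. $\square$

\section{General upper bounds for short cycles on a Riemann surface}

We first approximate a surface by a graph. Graphs may have loops and multiple edges. A \textit{cycle} is a closed edge path without repeated vertices or edges.

\begin{lem}\label{lem:graph}
Let $X$ be a surface of genus $\gamma$ without spherical components. There are at most $3\gamma$ disjoint cylinders $A_i$ of heights $a_i\ge4$, and a graph $\Gamma$ mapped into $X$, with at most $C\gamma$ vertices and edges. The graph has one \emph{special} edge $e_i$ crossing each $A_i$. If $e_i$ is given length $a_i$ and all other edges length $1$, the following holds.
\begin{itemize}
\item[(i)] Delete any set of cores from $X$ and the corresponding special edges from $\Gamma$. Then the rest of $\Gamma$ maps into the rest of $X$, bijectively on components and surjectively on $H_1$.
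\item[(ii)] There are open sets $U_e\subset X$, one for each edge, covering no point more than $C$ times, with the following property. The class of each cycle $z$ is represented by a map $u$ with $E(u)\le C\operatorname{length}(z)$ and $\{u\ne0\}\subset\bigcup_{e\in z}U_e$.
\item[(iii)] Let $X$ be hyperbolic. Cut it along disjoint simple closed geodesics, including all those of length at most $1/2$, and let $F$ be a component. Then the image of $H_1(F)$ in $H_1(X)$ is carried by a subgraph with at most $C(\area F+\ell(\partial F))$ edges, none of them special.
\end{itemize}
\end{lem}

\head{proof of Lemma~\ref{lem:graph}}
On a component of genus at least $2$ we start from the hyperbolic metric and use the collar theorem (\cite{b}, Chapter 4). The simple closed geodesics of length $\ell\le1/2$ have disjoint standard collars, and outside these the injectivity radius is at least $1/4$. In a conformal coordinate $x+iy$, $x\in\R/\Z$, the metric of such a collar is $t^2(dx^2+dy^2)$ with $t=\ell/\cos(\ell y)$. On its boundary $t=\ell\coth(\ell/2)\in[2,3]$. We take the cylinder $\{t\le1\}$, of height $2\arccos(\ell)/\ell>4$. We then replace $t$ by $\chi(t)$, where $\chi$ is a fixed smooth nondecreasing function with $\chi(t)=1$ for $t\le1$ and $\chi(t)=t$ for $t\ge3/2$.

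On a torus we take the flat metric with systole $1$. If its area $a$ is at least $5$, we choose a straight cylinder of circumference $1$ and height $a-1$.

The resulting conformal metric on $X$ has uniformly bounded curvature, and its injectivity radius is uniformly bounded from below. The cylinders are flat of circumference $1$. The complement $X_0$ of their interiors has area at most $C\gamma$.

Fix a small absolute constant $\epsilon>0$. The vertices of $\Gamma$ form a maximal $\epsilon$-separated subset of $X_0$. Vertices at distance at most $3\epsilon$ are joined by the shortest geodesic. The edge $e_i$ is a straight segment across $A_i$, with each end joined to a nearest vertex. By comparing areas, $\Gamma$ has at most $C\gamma$ vertices and edges, and each $\epsilon$-ball meets the edges in at most $C$ geodesic segments. By subdivision, every loop in $X_0$, and every path in $X_0$ between vertices, is homotopic within its $C\epsilon$-neighborhood to an edge path. This gives (i).

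It also gives (iii). Indeed, $F$ meets the $A_i$ only in half-cylinders along $\partial F$, so its loops can be pushed into $F\cap X_0$. Near $X_0$ the two metrics are comparable, and the hyperbolic $1$-neighborhood of $F$ has area at most $\area F+\ell(\partial F)\sinh1$.

For (ii), let $U_e$ be the $\epsilon$-neighborhood of $e$. On the universal covering of the component containing $z$, let $f$ be an integer-valued function that jumps by $1$ across each oriented lift of $z$. A deck transformation adds to $f$ its intersection number with $z$. The oscillation of $f$ on $\epsilon$-balls is at most $C$. Average $f$ over $\epsilon$-balls with a fixed smooth radial weight, normalized to total mass $1$. The result descends to a map $u$ into $\R/\Z$ with $[u]=[z]$ and $|du|\le C$. It vanishes outside $\bigcup_{e\in z}U_e$, a set of area at most $C\operatorname{length}(z)$. $\square$

\medskip
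Part (a) of the next lemma is the argument of \cite{bps}, Section 2. Part (b) rests on the Moore bound.

\begin{lem}\label{lem:girth}
Let $\Gamma$ be a graph with $n$ vertices and let $\phi$ be a linear map on $H_1(\Gamma)$ of rank at least $b$, where $b\ge1$ is an integer.
\begin{itemize}
\item[(a)] If the edges have positive weights of sum $W$, some cycle $z$ with $\phi(z)\ne0$ has weight at most $CW\log(2b)/b$.
\item[(b)] If $b\ge(d+1)n$ with $d\ge2$, some cycle $z$ with $\phi(z)\ne0$ has at most $2+2\log n/\log d$ edges.
\end{itemize}
\end{lem}

\head{proof of Lemma~\ref{lem:girth}}
Keep a spanning forest and $b$ further edges whose fundamental cycles have independent images. This subgraph has first Betti number $b$, and $\phi$ is injective on its homology. By the inequality of Bollob\'as, Szemer\'edi and Thomason \cite{bsz,bt}, a metric graph with Betti number $b$ and total length at most $W$ has a cycle of length at most $CW\log(2b)/b$. This is (a).

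In (b) the subgraph has at least $(d+1)n$ edges. Repeatedly deleting vertices of degree less than $d+1$ therefore leaves a nonempty graph of minimal degree at least $d+1$. If it has no cycle with at most $2j$ edges, a ball of radius $j$ in it contains more than $d^j$ vertices. This is impossible for $j=\lfloor\log n/\log d\rfloor+1$. $\square$

\medskip
Combining these lemmas with the surgery, we obtain our basic estimate.

\begin{lem}\label{lem:mass}
Let $X$ be a surface of genus $\gamma$, let $h\ge1$ and let $\dim V\le\gamma-h$. Then for every finite measure $\mu$
\[
N(X,\mu,V)\le C\left(\frac\gamma h\right)^{1/3}\log(2\gamma)+C\sqrt{\frac{|\mu|}h}\,\log(2h).
\]
\end{lem}

\head{proof of Lemma~\ref{lem:mass}}
Starting from $(X,\mu,V)$, we construct triples $(X_j,\mu_j,V_j)$ of genus $\gamma_j$ with $\dim V_j\le\gamma_j-h$. Spherical components are always discarded. Put $t_j=\gamma_j/h\ge1$. We stop as soon as we find a map $u$ on $X_j$ with
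\begin{equation}\label{eq:stop}
[u]\notin V_j,\qquad E(u)\le Ct_j^{1/3}\log(2\gamma_j),\qquad
\mu_j(\{u\ne0\})\le C\frac{|\mu_j|}{\gamma_j}\log(2\gamma_j).
\end{equation}
Apply Lemma~\ref{lem:graph} to $X_j$. Call a cylinder \textit{long} if its height is at least $4t_j^{1/3}$, and let $I$ be the span of the cores of the long cylinders.

\head{Case 1.} \textit{$\dim I\le\gamma_j/2$.}

Delete the special edges of the long cylinders. The homology of the remaining graph maps onto $I^\perp$. Its image in $H_1(X_j)/V_j$ has dimension at least $2\gamma_j-\dim I-\dim V_j>\gamma_j/2$. Give the edge $e$ the weight $1+\gamma_j\mu_j(U_e)/|\mu_j|$, or $1$ if $\mu_j=0$. The total weight is at most $C\gamma_j$. By Lemma~\ref{lem:girth}(a), some cycle with class outside $V_j$ has weight at most $C\log(2\gamma_j)$. Its edges have length at most $4t_j^{1/3}$, so Lemma~\ref{lem:graph}(ii) gives (\ref{eq:stop}).

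\head{Case 2.} \textit{$\dim I>\gamma_j/2$.}

Choose long cylinders whose cores form a basis of $I$. As $I$ is isotropic, there are at most $\gamma_j$ of them. Retain those of measure at most $4|\mu_j|/\gamma_j$. More than $\gamma_j/4$ are retained. If one of their cores is not in $V_j$, the linear map on that cylinder satisfies (\ref{eq:stop}). Otherwise we cut all retained cylinders. Lemma~\ref{lem:cut} gives the next triple, with
\[
t_{j+1}\le\tfrac34t_j,\qquad|\mu_{j+1}|\le|\mu_j|+ht_j^{2/3},\qquad
N_j\le\bigl(1+6\exp(-\pi t_j^{1/3})\bigr)N_{j+1},
\]
where $N_j=N(X_j,\mu_j,V_j)$.

\head{Summary:}
The $t_j$ decrease geometrically and stay at least $1$. So the process stops at some index $j$, the product of the factors above is at most $C$, and $|\mu_j|\le|\mu|+Cht_0^{2/3}$. By (\ref{eq:stop}) and Lemma~\ref{lem:squeeze},
\[
N_0\le CN_j\le C\log(2\gamma_j)\left(t_j^{1/3}+t_j^{-1/3}\sqrt{|\mu_j|/h}\right).
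\]
The lemma follows, since $t_j^{-1/3}\log(2ht_j)\le C\log(2h)$ and $\sqrt{|\mu_j|/h}\le\sqrt{|\mu|/h}+Ct_0^{1/3}$. $\square$

\section{Main theorems}

\head{proof of Theorem~\ref{thm:main}}
A product of Jacobians of total dimension $g$ is a limit of Jacobians of genus $g$ (\cite{fa}, Chapter III), and successive minima are continuous. So, as in \cite{bs}, lower bounds may be proved with products. Let $T_y=\C/(\Z+iy\Z)$ with $y>1$. The lattice of its Jacobian has an orthogonal basis with squared norms $1/y$ and $y$. The product $T_y^g$ has $m_{g+1}^2=y$, which settles the case $k>g$.

Now let $k\le g$ and put
\[
\lambda=\frac gh,\qquad M=\lambda^{1/3}\left(\frac{\log(2h)\log(2\lambda)}{\log(2g)}\right)^{2/3}.
\]
The number $M$ is the critical height of a cylinder in both bounds. It is chosen so that
\begin{equation}\label{eq:Phi}
\Phi=M\,\frac{\log(2g)}{\log(2\lambda)}=\sqrt{\frac\lambda M}\,\log(2h).
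\end{equation}
In particular $M\le\Phi$. Since $\log(2h)\le\log(2g)\le\log(2h)+\log(2\lambda)$, we have
\begin{equation}\label{eq:M}
c\sqrt\lambda\le M^{3/2}\le\sqrt\lambda\,\log(2\lambda).
\end{equation}
Let $\lambda_0$ be a large absolute constant.

\head{Case 1.} \textit{$\lambda\le\lambda_0$.}

Here $\Phi$ is comparable to $\log g$. The lower bound follows from Theorem~\ref{thm:bs}. The upper bound follows from (\ref{eq:mk}) and Lemma~\ref{lem:mass} with $\mu=0$.

\head{Case 2.a)} \textit{$\lambda>\lambda_0$: the upper bound.}

Let $S$ have genus $g$ and let $\dim V\le g-h$. By (\ref{eq:mk}) we must show that $N(S,0,V)\le C\Phi$. Apply Lemma~\ref{lem:graph} to $S$, and fix a large absolute constant $C_1$. We may assume that
\begin{equation}\label{eq:assume}
V\text{ contains all cores and all cycles of $\Gamma$ of length at most }C_1\Phi,
\end{equation}
since otherwise we are done.

Call the components of the complement of the cores \textit{pieces}. Each piece $P$ contains one component $\Gamma_P$ of the graph without its special edges. Call $P$ \textit{heavy} if $\Gamma_P$ has at least $M$ vertices. By (\ref{eq:assume}), the homology of every other piece maps into $V$.

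Form the metric graph that has the pieces as vertices and the cylinders as edges, of lengths $a_i$. For $0<x<M$, let $Q_x$ be the set of pieces at distance at most $x$ from a heavy piece. The set of $x$ for which exactly one end of $A_i$ lies in $Q_x$ has measure at most $a_i$. By averaging, we can fix $x$ so that $\sum1/a_i\le3g/M$, the sum being over the cylinders with exactly one end in $Q_x$.

Keep the cylinders that have height at most $M$ and both ends in $Q_x$, and cut all others. Each piece outside $Q_x$ becomes a component of its own, which we discard. Lemma~\ref{lem:cut} gives a triple $(Y,\mu_Y,V_Y)$ of some genus $\gamma$ with
\begin{equation}\label{eq:first}
\dim V_Y\le\gamma-h,\qquad|\mu_Y|\le\frac{9g}M,\qquad N(S,0,V)\le2N(Y,\mu_Y,V_Y).
\end{equation}

\begin{cla}\label{cla:genus}
We have $\gamma\le Cg/\sqrt M$.
\end{cla}

\head{proof of Claim~\ref{cla:genus}}
Let $\Gamma'$ consist of the graphs $\Gamma_P$, $P\in Q_x$, and the special edges of the kept cylinders. Then $H_1(\Gamma')$ maps onto $H_1(Y)$, and a class that maps into $V$ also maps into $V_Y$. Hence $H_1(\Gamma')\to H_1(S)/V$ has rank at least $2\gamma-\dim V_Y\ge\gamma$.

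Let $p$ be a vertex of $\Gamma'$. A shortest path from its piece to a heavy piece stays in $Q_x$ and uses cylinders of total height at most $M$, all of which are kept. So $p$ lies in a connected subgraph of $\Gamma'$ with at least $M$ vertices whose special edges have total length at most $M$. This subgraph contains a tree through $p$ with $\lceil M\rceil$ vertices. Thus at least $M$ vertices lie within distance $2M$ of $p$ in $\Gamma'$.

It follows that a maximal set of vertices of $\Gamma'$ with pairwise distances greater than $4M$ has $n\le Cg/M$ elements. Take a forest of shortest paths from all vertices to this set, and contract each of its trees. We obtain a graph with $n$ vertices and the same homology. A cycle in it with $j$ edges comes from a cycle of $\Gamma'$ of length at most $9Mj$.

If $\gamma\ge(\sqrt M+1)n$, then Lemma~\ref{lem:girth}(b) gives a cycle of $\Gamma'$ with class outside $V$ and length at most
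\[
9M\left(2+\frac{4\log n}{\log M}\right)\le CM\,\frac{\log(2g)}{\log(2\lambda)}=C\Phi.
\]
For large $C_1$ this contradicts (\ref{eq:assume}). Hence $\gamma<(\sqrt M+1)n$. $\square$

\head{Summary of Case 2.a):}
By (\ref{eq:first}), Claim~\ref{cla:genus} and Lemma~\ref{lem:mass},
\[
N(S,0,V)\le C\lambda^{1/3}M^{-1/6}\log(2g)+C\sqrt{\lambda/M}\,\log(2h).
\]
By (\ref{eq:M}) we have $\lambda^{1/3}\le CM$ and $M^{1/6}\ge c\log(2\lambda)$. So both terms are at most $C\Phi$ by (\ref{eq:Phi}).

\head{Case 2.b)} \textit{$\lambda>\lambda_0$: the lower bound.}

We use two known constructions. First, for every large prime $q\equiv1\pmod4$, Lubotzky, Phillips and Sarnak \cite{lps} give a connected $6$-regular graph with $q(q^2-1)$ or $q(q^2-1)/2$ vertices, girth at least $2\log_5q$ and second largest eigenvalue at most $2\sqrt5$. By the prime number theorem for progressions, we can choose such a graph $G$ with $n$ vertices, where $cg\le n\le g/6$. Its girth is at least $c\log(2g)$. As $6-2\sqrt5>1$, every complex function $(f_p)$ on its vertices, with mean $f_*$, satisfies
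\begin{equation}\label{eq:gap}
\sum_p|f_p-f_*|^2\le\sum_{\text{edges }pp'}|f_p-f_{p'}|^2.
\end{equation}

Second, in every genus $\gamma\ge2$ there is a closed hyperbolic surface with systole at least $c\log\gamma$ (see \cite{lp,ks}). Take one of genus $2h$, and let $B$ be this surface rescaled to area $100n$. Lengths are multiplied by a factor $s$ comparable to $\sqrt\lambda$. Hence $B$ has curvature $-1/s^2$ and
\begin{equation}\label{eq:sys}
\sys(B)\ge c\sqrt\lambda\,\log(2h).
\end{equation}
Since $\lambda_0$ is large, disks of radius $20$ in $B$ are embedded and almost Euclidean.

A maximal $20$-separated subset of $B$ has at most $n$ points. It extends to a maximal $1$-separated subset, which has at least $n$ points. Between the two we choose a set of exactly $n$ points, the \textit{sites}. We identify the sites with the vertices of $G$ by a bijection, to be chosen below.

Around each site remove six disks of radius $1/100$, with centers equally spaced on the circle of radius $1/4$. Call the remaining surface $B_0$. For each edge $pp'$ of $G$, join a hole at $p$ to a hole at $p'$ by a cylinder of height $M$. We use each hole once and glue proportionally to arc length. This gives a Riemann surface $S'$ of genus $g'=2h+3n\le g$.

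Let $Z$ be the union of $B$ and $G$, glued along the sites. Define $\Pi:S'\to Z$ as follows. Each cylinder is projected onto its edge. On $B_0$, the map collapses the $1/3$-neighborhood of each site to that site, stretches the ring between the radii $1/3$ and $1/2$ radially, and is the identity elsewhere. It is $C$-Lipschitz on $B_0$. The map $\Pi_*:H_1(S')\to H_1(Z)$ is onto and $\dim H_1(Z)=4h+3n$, so
\begin{equation}\label{eq:ker}
\dim\ker\Pi_*=3n.
\end{equation}

Put $\rho=M^{3/2}\ge20$. A \textit{jump} is a nonconstant geodesic arc in $B$ of length at most $3\rho$ whose endpoints are sites. Let $K$ be the graph obtained by adding all jumps to $G$ as edges. It maps to $Z$. For a small absolute constant $\epsilon>0$, put
\[
R=\epsilon\,\frac{\log(2g)}{\log(2\lambda)}=\frac{\epsilon\Phi}M.
\]

\begin{cla}\label{cla:random}
The bijection can be chosen so that the cycles of $K$ with at most $R$ edges span a subspace of $H_1(Z)$ of dimension at most $h$.
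\end{cla}

\head{proof of Claim~\ref{cla:random}}
For small $\epsilon$, no such cycle lies in $G$, by the girth bound. One that consists of jumps has length at most $3\rho R=3\epsilon\sqrt\lambda\log(2h)$ in $B$, and is contractible by (\ref{eq:sys}). It remains to count the \textit{mixed} cycles, those with edges of both kinds. If $R<2$ there are none. If $R\ge2$, then $2\lambda\le(2g)^{\epsilon/2}$, and so $h\ge\sqrt{2g}$.

By comparing areas in the universal covering of $B$, at most $Cs^2e^{(3\rho+1)/s}$ jumps start at any site. By (\ref{eq:M}), all degrees in $K$ are thus at most $\Delta=\lambda^C$.

Choose the bijection uniformly at random. A mixed cycle with $i\le R$ edges consists of $j$ paths in $G$ alternating with $j$ paths of jumps, which meet in $2j\le i$ distinct vertices. There are at most $2^i$ patterns for the kinds of its edges. For each pattern there are at most $n^{2j}\Delta^i$ choices of the $2j$ paths. The probability that the bijection matches their endpoints is at most $(n-2j)^{-2j}\le(2/n)^{2j}$. So, for small $\epsilon$, the expected number of mixed cycles with at most $R$ edges is at most
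\[
\sum_{i\le R}(4\Delta)^i\le(8\Delta)^R\le(2g)^{C\epsilon}\le\sqrt{2g}\le h.
\]
Some bijection therefore has at most $h$ of them. $\square$

\begin{cla}\label{cla:level}
There is an absolute constant $\epsilon'>0$ such that, if $\xi\in H_1(S',\Z)$ and $\|\xi\|^2\le\epsilon'\Phi$, then $\Pi_*\xi$ is a sum of cycles of $K$ with at most $R$ edges each.
\end{cla}

\head{proof of Claim~\ref{cla:level}}
Let $u$ be the harmonic map with $[u]=\xi$, and put $E=E(u)=\|\xi\|^2$ and $f=e^{2\pi iu}$. We first show that $f$ is close to a constant on most of $B_0$.

Extend $f|_{B_0}$ harmonically over the holes to a function $\tilde f$ on $B$. Its energy on a hole is at most $C$ times its energy on the surrounding ring of outer radius $2/100$. Let $f_p$ and $E_p$ be the mean and the energy of $\tilde f$ on the disk of radius $20$ about the site $p$. These disks cover $B$ with bounded overlap, so $\sum_pE_p\le CE$. By the Poincar\'e inequality, the integral of $|\tilde f-f_p|^2$ over the disk is at most $CE_p$. By the trace inequality, the mean of $f$ on the boundary of each hole at $p$ differs from $f_p$ by at most $C\sqrt{E_p}$. By Cauchy--Schwarz, the means of $f$ on the two ends of a cylinder $A$ differ by at most $(M\int_A|df|^2)^{1/2}$. Therefore $\sum_{pp'}|f_p-f_{p'}|^2\le CME$, and (\ref{eq:gap}) gives
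\[
\int_{B_0}|f-f_*|^2\le CME.
\]

There is an arc $U\subset\R/\Z$ of length $1/2$ on which $|e^{2\pi it}-f_*|\ge1$. So $B_0\cap u^{-1}(U)$ has area at most $CME$. As in the proof of Cheeger's inequality, the coarea formula yields
\[
\int_U\ell(B_0\cap u^{-1}(t))\,dt=\int_{B_0\cap u^{-1}(U)}|du|\le C\sqrt M\,E.
\]
Hence $\xi$ is represented by a regular level set $\sigma$, transverse to $\partial B_0$, with $\ell(\sigma\cap B_0)\le C\sqrt M\,E$.

Let $w_e$ be the algebraic number of times $\sigma$ crosses the cylinder of the edge $e$. Up to sign it is the degree of $u$ on the core, so $u$ has energy at least $Mw_e^2$ on this cylinder. As the $w_e$ are integers, $\sum|w_e|\le E/M$.

Thus $\Pi_*\xi$ is represented by $\sum w_ee$ together with closed curves and arcs in $B$. These have total length at most $C\sqrt M\,E$, and the arcs end at sites. Concatenate arcs as long as one ends where another begins. Then at most $\sum|w_e|$ arcs that are not closed remain. Each closed curve has length at most $C\epsilon'\sqrt M\,\Phi=C\epsilon'\sqrt\lambda\log(2h)$. For small $\epsilon'$ it is contractible by (\ref{eq:sys}), and we drop it.

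Divide each remaining arc, of length $l$ say, into at most $1+l/\rho$ parts of length at most $\rho$. Move the division points to nearest sites and straighten the parts. Each part becomes a jump or a constant path. We have now represented $\Pi_*\xi$ by a closed integral chain in $K$ whose number of edges, counted with multiplicity, is at most
\[
\frac{2E}M+\frac{C\sqrt M\,E}\rho\le\frac{C\epsilon'\Phi}M\le R
\]
for small $\epsilon'$. Such a chain is a sum of cycles with at most $R$ edges. $\square$

\head{Summary of Case 2.b):}
By (\ref{eq:ker}) and the two claims, the lattice vectors of $J(S')$ of squared norm at most $\epsilon'\Phi$ span a space of dimension at most $3n+h=g'-h$. For $y>\epsilon'\Phi$, those of $J(S')\times T_y^{g-g'}$ span a space of dimension at most $g-h=k-1$. Hence $\eta_k(g)\ge\epsilon'\Phi$.

This completes the proof of Theorem~\ref{thm:main}. $\square$

\head{proof of Corollary~\ref{thm:cor}}
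For $h=1$ we have $\Phi^3=g\log^22$. In general, (\ref{eq:Phi}) and (\ref{eq:M}) show that $\Phi/\log(2g)$ lies between $c\lambda^{1/3}/\log(2\lambda)$ and $C\lambda^{1/3}$. So it is bounded exactly when $\lambda=g/(g-k+1)$ is bounded. $\square$

\head{proof of Theorem~\ref{thm:small}}
Give $S$ its hyperbolic metric, assume that $g$ is large, and put
\[
L=2\log(4.5g),\qquad T=\frac2\pi\log(5g),\qquad t=\frac14\sqrt{\log g}.
\]
Call a simple closed geodesic of length $\ell\le L$ \textit{good} if it has an embedded collar of width $\min\{\ell/8,2\log L\}$. By the collar theorem, those with $\ell\le1$ have disjoint collars of width $1$. So they are good, and every good geodesic has a collar of width $1/8$.

The class of a good geodesic has squared norm at most $T$. Indeed, (\ref{eq:cap}) gives the bound $C\log L$ if $\ell\le16\log L$, and the bound $L/(\pi-CL^{-2})=L/\pi+o(1)$ otherwise.

Let $\mathcal A$ be a maximal family of good geodesics with pairwise distances at least $1$ that contains all those of length at most $1$. Let $n$ be its cardinality.

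\begin{cla}\label{cla:many}
We have $n\ge ge^{-2t}$.
\end{cla}

\head{proof of Claim~\ref{cla:many}}
Suppose not. Consider the $1$-Lipschitz function
\[
f(x)=\min_{\alpha\in\mathcal A}\log\bigl(\ell(\alpha)\cosh\dist(x,\alpha)\bigr),
\]
with $f=\infty$ if $\mathcal A$ is empty. The set $\{f\le t+1\}$ has area at most $2ne^{t+1}$. A geodesic segment of length $L/2$ that meets $\{f\le t\}$ spends time at least $1$ in this set. Since the geodesic flow preserves the Liouville measure, the proportion of such segments is at most $CLne^t/g\le CLe^{-t}<0.1$.

So there is a point from which a proportion at least $0.9$ of the segments stay in $\{f>t\}$. In the universal covering they sweep out an area of at least
\[
0.9\cdot2\pi(\cosh(L/2)-1)>4\pi(g-1)=\area S.
\]
Hence two distinct initial subsegments end at the same point of $S$. Their union contains a noncontractible simple closed curve of length at most $L$ on which $f>t$.

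We now shorten this curve. Let $\beta$ be any noncontractible simple closed curve of length at most $L$ on which $f\ge\tau$, where $\tau\ge6\log L$. Let $\beta^*$ be the simple closed geodesic homotopic to it. In the annular covering belonging to $\beta^*$, the orthogonal projection onto $\beta^*$ divides lengths at distance $d$ by at least $\cosh d$. This has two consequences. First, $\beta^*\notin\mathcal A$, as otherwise $\ell(\beta)\ge e^\tau>L$. In particular $\ell(\beta^*)>1$. Second, above every subarc of $\beta^*$ of length $1$ there is a point of $\beta$ with $\cosh d\le L$. So $\beta^*$ lies within distance $1+\log(2L)\le2\log L$ of $\beta$, and $f\ge\tau-2\log L$ on $\beta^*$.

Within distance $1$ of $\mathcal A$ we have $f\le1+\log L$, so $\beta^*$ has distance at least $1$ from $\mathcal A$. By maximality, $\beta^*$ is not good. The closure of its maximal collar therefore contains a simple geodesic arc of length at most $\min\{\ell(\beta^*)/4,4\log L\}$ that meets $\beta^*$ exactly at its ends. Together with the shorter subarc of $\beta^*$ between these ends, it forms a simple closed curve $\beta'$. This curve is noncontractible, because the hyperbolic plane has no geodesic loops or bigons. We have
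\[
\ell(\beta')\le\tfrac34\ell(\beta)\qquad\text{and}\qquad f\ge\tau-4\log L\ \text{ on }\beta'.
\]
As $t/\log^2L\to\infty$, we can repeat this step until the length is at most $1$, while still $f\ge6\log L$ on the curve. This contradicts $\ell(\beta^*)>1$. $\square$

\medskip
Let $V$ be the span of the lattice vectors of squared norm at most $T$, and suppose that $\dim V<k\le ge^{-4t}$. By the claim, $k\le n/8$. The classes of $\mathcal A$ lie in $V$, so cutting $S$ along $\mathcal A$ gives $v\ge n-k$ components. They have $2n$ boundary curves in total. Hence at least $(3v-2n)/2\ge n/4$ components have at most two boundary curves. At least $n/8\ge k$ of these have area at most $32\pi g/n\le32\pi e^{2t}$.

Each such component $F$ has genus $p\ge1$, and $2\pi p\le\area F\le4\pi p$. Its handles span a symplectic subspace $W_F\subset H_1(S)$ of dimension $2p$. These subspaces are mutually orthogonal, so their sum is direct. Since $\dim V<k$, we can choose $F$ with $W_F\cap V=0$.

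The boundary curves of $F$ have half-collars of width $1/8$ in $F$, so $\ell(\partial F)\le Cp$. By Lemma~\ref{lem:graph}(iii), $W_F$ is carried by a subgraph with at most $Cp$ edges, all of length $1$. Lemmas~\ref{lem:girth}(a) and \ref{lem:graph}(ii) now give a lattice vector outside $V$ of squared norm at most
\[
C\log(4p)\le C\sqrt{\log g}<T.
\]
This contradicts the definition of $V$. Hence $m_k(J(S))^2\le T$. $\square$

\end{document}
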